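\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bq}{\bar q}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fpras}{\mathsf{FPRAS}}
\newcommand{\BIS}{\#\mathsf{BIS}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\dl}{\mathrm{d}}
\newcommand{\ab}{\mathrm{a}}

\title{The Critical Field for the Ferromagnetic Potts Model\\ on General Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the ferromagnetic $q$-state Potts model with an external field $h\geq 0$ favoring one color, we determine how strong the field must be for the partition function to be efficiently approximable on all graphs with arbitrary couplings. When $q=2$, Jerrum and Sinclair (1993) gave an $\fpras$ for every field. When $q\geq 3$, Goldberg and Jerrum (2012) proved that the problem is $\BIS$-hard at $h=0$. We show that for every $q\geq 3$ there is a sharp computational threshold at
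\[
h_c(q)=\ln(q-1)-\frac{2(q-2)}{q}.
\]
The problem is $\BIS$-hard when $h<h_c(q)$, and it has an $\fpras$ when $h>h_c(q)$. We also prove that for $h>h_c(q)$ the Gibbs measure on $\Z^d$ is unique, in every dimension and at every temperature. Our argument on trees resembles the approach of Vera, Vigoda and Yang (2013), who certify decay of correlations on a family of trees by a piecewise linear solution of a functional inequality. For the Potts model a single linear function works for all trees, and we show that the resulting bound on influences holds on all graphs.
\end{abstract}

\section{Introduction}

The Potts model is a model of magnetism whose configurations are the colorings $\sigma:V\to\{1,\dots,q\}$ of a finite graph $G=(V,E)$. Each edge has a coupling $J_e>0$, and we write $v_e=e^{J_e}-1$. Each vertex has a field $h_u\geq 0$ favoring color $1$, and we write $y_u=e^{-h_u}$. The partition function is
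\begin{equation}\label{eq:potts}
Z=\sum_{\sigma}\ \prod_{e=uw:\ \sigma_u=\sigma_w}(1+v_e)\prod_{u:\ \sigma_u\neq 1}y_u ,
\end{equation}
and the Gibbs measure gives each $\sigma$ probability proportional to its term in this sum.

When $q=2$, every positive field rules out a singularity of the free energy, by the theorem of Lee and Yang \cite{LY}. Moreover, $Z$ has a fully polynomial randomized approximation scheme ($\fpras$) for all couplings and all nonnegative fields \cite{JS}. The situation is different for $q\geq 3$. On the complete graph there is a first-order phase transition, and Goldberg and Jerrum \cite{GJ12} used it to prove that approximating $Z$ at zero field is $\BIS$-hard. This means that it is at least as hard as approximately counting independent sets in bipartite graphs \cite{DGGJ}. A basic question is therefore which fields, for $q\geq 3$, restore efficient approximation and exclude phase coexistence.

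On the complete graph the first-order transition persists for small fields, and it ends at
\[
h_c(q)=\ln(q-1)-\frac{2(q-2)}{q};
\]
see \cite{BCC,GRW}. For example, $h_c(3)\approx 0.0265$ and $h_c(4)\approx 0.0986$. Biskup, Chayes and Crawford \cite{BCC} showed that first-order transitions in a positive field also occur for lattice models close to mean-field theory. In the other direction, the results that we know of are perturbative. For instance, Hansen and Klausen \cite{HK} use a cluster expansion to exclude a transition on $\Z^d$ once the field exceeds a bound which grows like $\ln(qd)$.

On the algorithmic side, field thresholds have been studied closely for ferromagnetic systems with two spins \cite{GL,FGY}. For $q\geq 3$, recent work gives rapid mixing at zero field on random regular graphs in the uniqueness regime \cite{BGPZ}, and subexponential-time algorithms for log-supermodular models, including the random-cluster model \cite{LiuYin}. To our knowledge the critical field for general graphs was not known for any $q\geq 3$.

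We show that it equals $h_c(q)$. For fixed $q$ and fixed rational $y=e^{-h}\in(0,1]$, let $\textsc{Potts}(q,h)$ be the problem of approximating $Z$ with the uniform field $h$, given a graph and positive rational weights $v_e$. Our first result is the lower bound.

\begin{theorem}\label{thm:hard}
For every integer $q\geq 3$ and every $0\leq h<h_c(q)$, the problem $\textsc{Potts}(q,h)$ is $\BIS$-hard under approximation-preserving reductions.
\end{theorem}

Our main result is a matching algorithm. It applies to noninteger $q$ as well (see \eqref{eq:rc}), and it needs a smaller field when all the couplings are strong. For $v>0$ let
\begin{equation}\label{eq:hcv}
h_c(q,v)=\ln(q-1)-\frac{B}{B-1}\,\ln\frac{(q-1)(1+v)}{q-1+v},
\qquad B=\sqrt{\frac{(1+v)(q-1+v)}{q-1}} .
\end{equation}
We will see that $0\leq h_c(q,v)\leq\min\{h_c(q),\,(q-2)/(1+v)\}$. Given $\delta>0$, we consider instances with
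\begin{equation}\label{eq:assume}
h_u\ \geq\ \delta+h_c(q,v_e)\qquad\text{for all }u\in V\text{ and }e\in E .
\end{equation}

\begin{theorem}\label{thm:fpras}
Fix a rational $q>2$ and $\delta>0$. There is an $\fpras$ for $Z$ on all instances with rational $v_e,y_u$ that satisfy \eqref{eq:assume}. In particular, $\textsc{Potts}(q,h)$ has an $\fpras$ for every $h>h_c(q)$.
\end{theorem}

Since $e^{-h_c(q)}$ is irrational, Theorems \ref{thm:hard} and \ref{thm:fpras} classify every problem $\textsc{Potts}(q,h)$ with integer $q\geq3$. No bound on the degrees or the couplings is assumed. Theorem \ref{thm:fpras} also gives an $\fpras$ for an arbitrarily small fixed field $h>0$ whenever all $J_e\geq\ln(2q/h)$. In contrast, at zero field the problem is $\BIS$-hard at every fixed temperature \cite{GJ12}.

The same proof bounds the influence of arbitrary boundary conditions. Let $\Lambda_R(o)$ be the ball of radius $R$ around a vertex $o$, and let $J_*=\max_u\sum_{e\ni u}J_e$.

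\begin{theorem}\label{thm:wsm}
Let $q\geq 3$ be an integer and assume \eqref{eq:assume}. Let $\xi$ be a coloring of a set $U\subseteq V$. The Gibbs measure conditioned on $\xi$ can be coupled with the Gibbs measure conditioned on all of $U$ having color $1$ so that, for every vertex $o$ and every integer $0\leq R\leq\dist(o,U)$,
\[
\Pr[\text{the two colorings differ at }o]\ \leq\ |\Lambda_R(o)|\,(1+\delta/J_*)^{-R}.
\]
Consequently, for $h>h_c(q)$ the Potts model on $\Z^d$ has a unique Gibbs measure, for every $d$ and every coupling $J>0$.
\end{theorem}

Our approach on trees resembles the work of Vera, Vigoda and Yang \cite{VVY} on the hard-core model. They treat the contraction condition for a tree recurrence as a system of inequalities that is linear in an unknown function $\Psi$, and they solve it with piecewise linear functions for a whole family of trees at once. For the Potts recurrence, the function $\Psi(z)=z-h_c(q)$ is a solution for the family of all weighted trees. After a change of variables, the one-variable inequality behind this is due to Guo and Lu \cite{GL}.

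The difficulty is to pass from trees to graphs. Weitz's self-avoiding walk tree \cite{Weitz} does not extend to general multi-spin systems \cite{Sly}. Even with two spins, it is pointed out in \cite{VVY} that this tree admits boundary conditions which the graph does not, and here a neighbor fixed to an unfavored color can cancel the field. We therefore work on the graph itself. We couple two conditional measures by growing their set of disagreement one edge at a time, in such a way that the fields outside this set only increase. The correlations inside the set are recorded by a decreasing function $f$. Once an entropy term for $f$ is added to the potential, each step is controlled by the inequality for trees. This construction is the main new ingredient.

Section \ref{sec:prelim} recalls the random-cluster representation and spectral independence. Section \ref{sec:message} solves the functional inequality on trees and states its extension to graphs. Theorems \ref{thm:hard}, \ref{thm:fpras} and \ref{thm:wsm} are proved in Sections \ref{sec:hard}, \ref{sec:fpras} and \ref{sec:wsm}. The extension to graphs is proved in Section \ref{sec:proof}.

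\section{Preliminaries}\label{sec:prelim}

Graphs may have loops and parallel edges. We write $\bq=q-1$, $v^A=\prod_{e\in A}v_e$, $y^S=\prod_{u\in S}y_u$, and $A+e=A\cup\{e\}$. The \emph{clusters} of $A\subseteq E$ are the vertex sets of the components of $(V,A)$.

\subsection{The Random-Cluster Representation}

For real $q>2$ define
\begin{equation}\label{eq:rc}
\phi(A)=v^A\prod_{\text{clusters }C\text{ of }A}\bigl(1+\bq\,y^C\bigr),
\qquad Z=\sum_{A\subseteq E}\phi(A).
\end{equation}
The random-cluster measure is $\phi/Z$. A \emph{pair} $(S,A)$ consists of an edge set $A$ and a union $S$ of clusters of $A$. Give it the weight $v^Ay^S\bq^{\,k}$, where $k$ is the number of clusters in $S$. Summing over $S$ gives $\phi(A)$.

For integer $q$, expanding the product over edges in \eqref{eq:potts} shows that the two definitions of $Z$ agree. It also shows how to obtain a Potts coloring from a random pair \cite{ES}: give color $1$ to $V\setminus S$, and give each cluster in $S$ an independent uniform color from $\{2,\dots,q\}$.

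The following monotonicity is known \cite{BBCK}.

\begin{lemma}\label{lem:fkg}
Let $y\in[0,1]^V$. For $e\notin A$, the ratio $\phi(A+e)/\phi(A)$ lies in $[v_e/q,\,v_e]$ and is nondecreasing in $A$. Hence any two nonincreasing functions of $A$ are nonnegatively correlated under $\phi/Z$.
\end{lemma}

\begin{proof}
The ratio is $v_e$ if $A$ connects the endpoints of $e$. If they lie in distinct clusters $C,C'$, it is $v_e\,g(y^C,y^{C'})$, where
\[
g(x,x')=\frac{1+\bq xx'}{(1+\bq x)(1+\bq x')}.
\]
On $[0,1]^2$ the function $g$ is nonincreasing in each variable, with $g(0,0)=1$ and $g(1,1)=1/q$. This gives the first claim. The second is the FKG inequality \cite{FKG}.
\end{proof}

Conditioning on $e\notin A$ amounts to deleting $e$. Conditioning on $e\in A$ amounts to contracting $e$, where the fields of two merged vertices are added. Both operations preserve \eqref{eq:assume}.

\subsection{Spectral Independence}

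Consider a distribution of full support on the subsets $A$ of $E$. Its influence matrix has zero diagonal, and its other entries are $\Pr[e'\in A\mid e\in A]-\Pr[e'\in A\mid e\notin A]$. The Glauber dynamics picks a uniformly random element of $E$ and resamples it conditional on the others.

\begin{lemma}[Anari, Liu and Oveis Gharan \cite{ALO}]\label{lem:alo}
Suppose that for each $1\leq j<|E|$, and for each way of fixing all but $j+1$ elements, the influence matrix of the conditional distribution has largest eigenvalue at most $\lambda_j<j$. Then the Glauber dynamics has spectral gap at least $|E|^{-1}\prod_{j=1}^{|E|-1}(1-\lambda_j/j)$.
\end{lemma}

\section{Message Passing Approach for Bounding Influences}\label{sec:message}

We begin with trees. For a vertex $w$ let $z_w=\ln\bigl(\bq\Pr[w\notin S]/\Pr[w\in S]\bigr)$, computed in the subtree rooted at $w$. These messages satisfy
\[
z_w=h_w+\sum_{u\text{ child of }w}\psi_{\bq,v_{wu}}(z_u),
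\qquad\text{where}\quad
\psi_{m,v}(z)=\ln\frac{1+v+me^{-z}}{1+(m+v)e^{-z}} .
\]
In these coordinates the functional inequality of \cite{VVY} asks for a positive function $\Psi$ such that
\begin{equation}\label{eq:func}
\sum_{u\text{ child of }w}\psi_{\bq,v_{wu}}'(z_u)\,\Psi(z_u)<\Psi(z_w).
\end{equation}
Take $\Psi(z)=z-\eta$. If $\psi'(z)(z-\eta)\leq\psi(z)$ for all $z\geq0$, then the left side of \eqref{eq:func} is at most $\Psi(z_w)-(h_w-\eta)$, whatever the number of children. We now find the best such $\eta$.

\subsection{A Linear Solution for All Trees}

The first formula below is a form of the key inequality of \cite{GL}. We include a proof.

\begin{lemma}\label{lem:tree}
Let $m\geq 1$, $v>0$ and $\psi=\psi_{m,v}$. Then
\[
\max_{z\geq 0}\Bigl(z-\frac{\psi(z)}{\psi'(z)}\Bigr)=h_c(m+1,v),
\qquad
0\leq h_c(m+1,v)\leq\min\Bigl\{h_c(m+1),\ \frac{m-1}{1+v}\Bigr\}.
\]
In particular $h_c(2,v)=0$.
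\end{lemma}

\begin{proof}
We have $\psi(0)=0$ and
\[
\psi'(z)=\frac{(1+v)(m+v)-m}{(1+v)e^{z}+m(m+v)e^{-z}+(1+v)(m+v)+m}>0 .
\]
Thus $\psi'$ increases up to $z_0=\frac12\ln\frac{m(m+v)}{1+v}\geq 0$ and then decreases. The derivative of $z-\psi/\psi'$ is $\psi\psi''/(\psi')^2$, so the maximum is attained at $z_0$. It is at least the value at $z=0$, which is $0$. With $B=\sqrt{(1+v)(m+v)/m}$, substitution gives
\[
\psi(z_0)=\frac12\ln\frac{m(1+v)}{m+v},\qquad z_0=\ln m-\psi(z_0),\qquad \psi'(z_0)=\frac{B-1}{B+1}.
\]
This yields \eqref{eq:hcv}.

Put $x=1+v$ and $x'=1+v/m$, so that $B=\sqrt{xx'}\leq(x+x')/2$. Using $\ln(x/x')\geq 2(x-x')/(x+x')$,
\[
\frac{B}{B-1}\ln\frac{x}{x'}\ \geq\ \frac{x+x'}{x+x'-2}\cdot\frac{2(x-x')}{x+x'}=\frac{2(m-1)}{m+1}.
\]
Hence $h_c(m+1,v)\leq h_c(m+1)$. Finally, $B/(B-1)\geq1$ gives $h_c(m+1,v)\leq\ln\frac{m+v}{1+v}\leq\frac{m-1}{1+v}$.
\end{proof}

On graphs we will use Lemma \ref{lem:tree} in the following form.

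\begin{lemma}\label{lem:scalar}
Let $m\in\{1,\bq\}$, $v>0$, $\eta\geq h_c(q,v)$ and $\frac1{1+v}<t\leq 1$. Put
\[
s=\ln\frac1t,\qquad a=(1-t)m+v,\qquad b=1+v-\frac1t,\qquad
\Theta=\eta-\ln\frac ab+s\Bigl(\frac1{bt}+\frac{tm}{a}\Bigr).
\]
Then $\Theta\geq 0$ and $v/b\leq 2\Theta+2+2\ln q$.
\end{lemma}

\begin{proof}
The function $\psi=\psi_{m,v}$ increases from $0$ to $\ln(1+v)$, so $s=\psi(z)$ for some $z\geq0$. Let
\[
r=e^{-z},\qquad N_0=1+(m+v)r,\qquad N_1=1+v+mr,\qquad Q=v(1+m+v).
\]
Then $t=N_0/N_1$, $a=Q/N_1$, $b=rQ/N_0$ and $\psi'(z)=rQ/(N_0N_1)$. In particular $\ln(a/b)=z-s$. Since $rQ+N_1=(1+v)N_0$,
\[
1+\frac1{bt}+\frac{tm}{a}=\frac{rQ+N_1+mrN_0}{rQ}=\frac1{\psi'(z)} .
\]
Therefore $\Theta=\eta-z+\psi(z)/\psi'(z)$. By Lemma \ref{lem:tree} this is nonnegative for both values of $m$.

For the second claim, note that $s/(bt)\geq(1-t)/(bt)=v/b-1$, and that $a\leq qv$ because $1-t\leq v$. Using $\eta\geq0$ and $\ln x\leq x/2$, we get
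\[
\Theta\ \geq\ \frac vb-1-\ln\frac vb-\ln q\ \geq\ \frac{v}{2b}-1-\ln q .\qedhere
\]
\end{proof}

\subsection{States}

On a general graph the root is replaced by a set of vertices, together with a weight on the ways in which this set can be connected. Fix $\eta\geq 0$.

\begin{definition}\label{def:state}
A \emph{state} consists of
\begin{itemize}
\item a graph $(V,F)$ with edge weights $v_e>0$ such that $h_c(q,v_e)\leq\eta$;
\item a nonempty set $W\subseteq V$, and finite fields $h_x\geq\eta$ for $x\notin W$;
\item a nonincreasing function $f:2^F\to[0,\infty)$ with $f(\emptyset)>0$, such that $f(A)$ depends only on which vertices of $W$ are connected to each other by $A$.
\end{itemize}
\end{definition}

Given a state, let
\[
\omega(S,A)=v^A\,y^{S\setminus W}\,\bq^{\,k_W(S,A)},
\]
where $k_W(S,A)$ counts the clusters in $S$ that are disjoint from $W$. We compare two distributions on pairs.
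\begin{itemize}
\item $\mu_+$ is proportional to $\omega(S,A)$ on the pairs with $S\cap W=\emptyset$.
\item $\mu_-$ is proportional to $\omega(S,A)f(A)$ on the pairs with $W\subseteq S$.
\end{itemize}
Their normalizing constants are $Z_+$ and $Z_-$, and their expectations are $\E_+$ and $\E_-$. The \emph{influence} on a vertex $x$ is $I(x)=\mu_-(x\in S)-\mu_+(x\in S)$, which equals $1$ on $W$. We set
\[
\cI=\sum_{x\notin W}I(x),\qquad T=\sum_{x\notin W}(h_x-\eta)\,I(x),\qquad \Delta=\E_+|A|-\E_-|A| .
\]
The \emph{potential} of the state is
\[
\Phi=\ln\frac{Z_+}{Z_-}+\E_-\bigl[\ln f(A)\bigr].
\]
If $W=\{w\}$ is the root of a tree and $f\equiv1$, then $\Phi=z_w-h_w$. This is the quantity that bounded the left side of \eqref{eq:func}.

\subsection{Contraction Principle}

The next lemma extends the bound from trees to all states. We prove it in Section \ref{sec:proof}.

\begin{lemma}\label{lem:main}
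Every state has the following properties.
\begin{enumerate}
\item[(a)] There is a coupling of $(S_+,A_+)\sim\mu_+$ and $(S_-,A_-)\sim\mu_-$ such that $S_+\subseteq S_-$, and every cluster of $A_+$ inside $S_+$ is also a cluster of $A_-$. In particular $I(x)=\Pr[x\in S_-\setminus S_+]\geq0$.
\item[(b)] $T\leq\Phi$.
\item[(c)] $\Delta\leq 2(\Phi-T)+|W|+(3+2\ln q)\,\cI$.
\end{enumerate}
\end{lemma}

\section{Lower Bound on the Critical Field}\label{sec:hard}

The case $h=0$ of Theorem \ref{thm:hard} is the theorem of Goldberg and Jerrum \cite{GJ12}. So fix an integer $q\geq3$ and $0<h<h_c(q)$. As in \cite{GJ12}, our gadget is a clique with two coexisting phases. The gadgets simulate a ferromagnetic Ising model with local fields, which encodes $\BIS$ as in \cite{GJ07}. Implicit constants in this section depend only on $q$ and $h$.

\subsection{The Two Phases of a Clique}

For a probability vector $\rho=(\rho_1,\dots,\rho_q)$ let
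\[
\mathcal F(\rho)=\frac\beta2\|\rho\|^2-\sum_{c}\rho_c\ln\rho_c-h(1-\rho_1),
\qquad \beta=\frac{2\bq\,(\ln\bq-h)}{q-2}>0,
\]
where the norm is Euclidean. The maximizers of $\mathcal F$ are known \cite{BCC,GRW}. We prove the facts that we need.

\begin{lemma}\label{lem:phases}
The function $\mathcal F$ has exactly two maximizers $\rho^0,\rho^1$. They satisfy $\rho^0_1<\frac12<\rho^1_1$ and $\|\rho^0\|<\|\rho^1\|$. There is $\gamma>0$ such that $\mathcal F(\rho)\leq\max\mathcal F-\gamma\min_{\tau\in\{0,1\}}\|\rho-\rho^\tau\|^2$ for all $\rho$.
\end{lemma}

\begin{proof}
Let $\rho$ be a maximizer. It is interior, because the entropy has infinite slope at the boundary. Exchanging two coordinates shows that $\rho_1\geq\rho_c$ for all $c\geq2$. The first-order conditions are
\[
\beta\rho_c-\ln\rho_c=\beta\rho_1-\ln\rho_1+h\qquad(c\geq2),
\]
so in fact $\rho_1>\rho_c$. The second-order condition for moving mass between colors $1$ and $c$ is $2\beta\leq1/\rho_1+1/\rho_c$, and hence $\rho_c<1/\beta$. Since $\beta x-\ln x$ is strictly decreasing on $(0,1/\beta)$, it follows that $\rho_2=\dots=\rho_q$.

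On the segment $\rho_2=\dots=\rho_q$ write $\rho_1=(1+x)/2$. Our choice of $\beta$ cancels the term linear in $x$, leaving
\[
\mathcal F=\frac\beta2+H\Bigl(\frac{1+x}2\Bigr)-\frac\kappa4(1-x^2),\qquad \kappa=\frac{q\,(\ln\bq-h)}{q-2},
\]
where $H$ is the binary entropy in nats. The assumption $h<h_c(q)$ says exactly that $\kappa>2$. The derivative in $x$ is $\kappa x/2-\operatorname{artanh}x$, so there are two maximizers $\pm x_*$ with $x_*>0$, and the second derivative is negative at both. Both have $\rho_1>1/q$, and on that part of the segment $\|\rho\|$ is strictly increasing in $\rho_1$.

The Hessian of $\mathcal F$ is diagonal with entries $\beta-1/\rho_c$. At a maximizer it is negative along the segment. It is also negative on the vectors with first coordinate zero and sum zero, because $\rho_c<1/\beta$. There are no cross terms between these two subspaces. Both maxima are therefore nondegenerate, and the last claim follows by compactness.
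\end{proof}

\subsection{Proof of Theorem \ref{thm:hard}}

Let a bipartite graph be given, with parts $L$ and $L'$, with $M\geq2$ vertices, and with edge set $\mathcal E$. We write its edges as $ij$ with $i\in L$. Let $\varepsilon\in(0,1)$ be the required accuracy, and put $K=M+\lceil10/\varepsilon\rceil$ and
\[
Y=\sum_{\tau\in\{0,1\}^{L\cup L'}}\exp\Bigl(-K\sum_{ij\in\mathcal E}\tau_i(1-\tau_j)\Bigr).
\]
The exponent vanishes exactly when $\{i\in L:\tau_i=1\}\cup\{j\in L':\tau_j=0\}$ is independent. The other terms sum to at most $2^Me^{-K}\leq\varepsilon/10$. So it suffices to approximate $Y$.

Let $N=\lceil C_0(M/\varepsilon)^{12}\rceil$ for a large constant $C_0$. For a probability vector $\rho$ with $N\rho$ integral, define
\[
\pi(\rho)=\binom{N}{N\rho_1,\dots,N\rho_q}\exp\Bigl(N\Bigl(\frac\beta2\|\rho\|^2-h(1-\rho_1)\Bigr)\Bigr).
\]
Say that $\rho$ has phase $1$ if $\rho_1\geq\frac12$, and phase $0$ otherwise. Let $\Pi_\tau$ be the total weight of phase $\tau$, and let $\Pi=\Pi_0+\Pi_1$. The standard bounds on multinomial coefficients give $(N+1)^{-q}e^{N\mathcal F(\rho)}\leq\pi(\rho)\leq e^{N\mathcal F(\rho)}$. Each maximizer is within $O(1/N)$ of an allowed vector. Hence Lemma \ref{lem:phases} implies that $|\ln(\Pi_1/\Pi_0)|=O(\ln N)$, and that a sample $\rho$ from $\pi/\Pi$, with phase $\tau$, satisfies
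\begin{equation}\label{eq:conc}
\Pr\bigl[\|\rho-\rho^{\tau}\|>N^{-1/3}\bigr]\leq N^{O(1)}e^{-\gamma N^{1/3}} .
\end{equation}

Let $\alpha=K/\|\rho^1-\rho^0\|^2$, and define $\alpha_i$ for each vertex $i$ by
\begin{equation}\label{eq:tune}
\frac{\alpha_i}2\bigl(\|\rho^1\|^2-\|\rho^0\|^2\bigr)+\alpha\deg(i)\,\langle\rho^0,\rho^1-\rho^0\rangle+\ln\frac{\Pi_1}{\Pi_0}=-K\deg(i)\,\mathbf 1[i\in L].
\end{equation}
Then $\Gamma:=\sum_i|\alpha_i|+\alpha|\mathcal E|=O(KM^2+M\ln N)$. Replace each vertex $i$ by a clique on $N$ vertices with coupling $J_i=\beta/N+\alpha_i/N^2$, which is positive when $C_0$ is large. For each $ij\in\mathcal E$, join every vertex of clique $i$ to every vertex of clique $j$ with coupling $\alpha/N^2$.

Group the colorings of this graph by the color frequencies $\rho^{(i)}$ in the cliques. This gives
\[
Z=e^{-N\sum_iJ_i/2}\;\Pi^M\;\E\,e^{\mathcal U},\qquad
\mathcal U=\sum_i\frac{\alpha_i}2\|\rho^{(i)}\|^2+\alpha\sum_{ij\in\mathcal E}\langle\rho^{(i)},\rho^{(j)}\rangle,
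\]
where the $\rho^{(i)}$ are independent samples from $\pi/\Pi$. Let $\tau_i$ be the phase of $\rho^{(i)}$. Let $\overline{\mathcal U}(\tau)$ be the value of $\mathcal U$ when each $\rho^{(i)}$ is replaced by $\rho^{\tau_i}$. Both quantities are at most $\Gamma$ in absolute value, and they differ by at most $2\Gamma\max_i\|\rho^{(i)}-\rho^{\tau_i}\|$. By \eqref{eq:conc},
\[
\frac{\E\,e^{\mathcal U}}{\E\,e^{\overline{\mathcal U}}}=1+O\bigl(\Gamma N^{-1/3}\bigr)+O\bigl(MN^{O(1)}e^{2\Gamma-\gamma N^{1/3}}\bigr).
\]
This lies in $[e^{-\varepsilon/10},e^{\varepsilon/10}]$ when $C_0$ is large.

Now expand $\overline{\mathcal U}$ as a multilinear polynomial in $\tau$. The coefficient of $\tau_i\tau_j$ is $K$ for $ij\in\mathcal E$, and the linear coefficients are determined by \eqref{eq:tune}. We obtain
\[
\Pi^M\,\E\,e^{\overline{\mathcal U}}=\sum_\tau e^{\overline{\mathcal U}(\tau)}\prod_i\Pi_{\tau_i}=\Pi_0^M\,e^{\overline{\mathcal U}(0)}\,Y .
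\]

The constants $\beta,\rho^0,\rho^1$ can be computed to polynomially many digits in polynomial time, and $\Pi_0,\Pi_1$ are sums of polynomially many positive terms. So the factor relating $Z$ to $Y$ can be computed within $e^{\pm\varepsilon/10}$. We can also choose positive rational weights $v_e$ that realize each coupling within $\varepsilon/(10M^2N^2)$, which changes $Z$ by a factor of at most $e^{\varepsilon/10}$. One call to $\textsc{Potts}(q,h)$ with accuracy $\varepsilon/10$ then approximates the number of independent sets within $e^{\pm\varepsilon}$. \qed

\section{An FPRAS above the Critical Field}\label{sec:fpras}

We show that the Glauber dynamics for the random-cluster measure mixes in polynomial time. For $q=2$, a coupling bound on influences in the presence of a field was used for sampling by Chen and Zhang \cite{CZ}. Assume \eqref{eq:assume}, and set $\eta=\max_eh_c(q,v_e)$ and
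\[
C=\Bigl\lceil\,2+2\ln q\,\Bigl(2+\frac{3+2\ln q}{\delta}\Bigr)\Bigr\rceil .
\]

\begin{lemma}\label{lem:edges}
The influence matrix of the random-cluster measure has entries in $[0,1-1/q]$ and row sums at most $C$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:fkg} the entries are nonnegative, and the probability of $e'\in A$ given any other edges lies in $[v_{e'}/(q+v_{e'}),\,v_{e'}/(1+v_{e'})]$. This interval has length at most $1-1/q$.

We next claim that setting $y_w=0$ at a single vertex $w$ increases $\E|A|$ by at most $C/2$. Consider the state with $W=\{w\}$ and $f\equiv1$, and let $p=\Pr[w\in S]$. The distribution on pairs is $(1-p)\mu_++p\mu_-$, and setting $y_w=0$ turns it into $\mu_+$. So the increase is $p\Delta$. Since $p/(1-p)=\bq\,y_wZ_-/Z_+$, we have $\Phi\leq\ln(\bq/p)$, and thus
\[
p\,\Phi\leq p\ln\bq+H(p)\leq\ln q .
\]
Lemma \ref{lem:main}(a,b) gives $0\leq\delta\,\cI\leq T\leq\Phi$. Then Lemma \ref{lem:main}(c) gives
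\[
p\Delta\leq p+p\,\Phi\Bigl(2+\frac{3+2\ln q}{\delta}\Bigr)\leq\frac C2 ,
\]
as claimed. By continuity the claim also holds when another vertex already has $y_u=0$.

Now consider the row of an edge $e=uw$. A loop has no influence, so assume $u\neq w$. The row sum is $\E_{G/e}|A|-\E_{G-e}|A|$. Let $\nu$ be the random-cluster measure of $G-e$ with $y_u=y_w=0$. The measure of $G/e$ has density proportional to $1+\bq\,y^{C_u\cup C_w}$ with respect to $\nu$, where $C_u,C_w$ are the clusters of $u,w$ and $y$ denotes the original weights. This density is nonincreasing in $A$, so $\E_{G/e}|A|\leq\E_\nu|A|$ by Lemma \ref{lem:fkg}. Applying the claim twice gives $\E_\nu|A|\leq\E_{G-e}|A|+C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fpras}]
Fixing any set of edges gives another instance satisfying \eqref{eq:assume}. By Lemma \ref{lem:edges}, we can apply Lemma \ref{lem:alo} with $\lambda_j=\min\{C,(1-1/q)j\}$. The spectral gap is therefore at least
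\[
\frac{q^{-C}}{|E|}\prod_{j=C+1}^{|E|-1}\Bigl(1-\frac Cj\Bigr)\ \geq\ q^{-C}\,|E|^{-C-1}.
\]
The chain has nonnegative eigenvalues, and each step takes polynomial time. By Lemma \ref{lem:fkg}, every edge set has probability at least $\prod_e\min\{v_e/(q+v_e),\,1/(1+v_e)\}$, whose logarithm is polynomially bounded in the input size. Hence we can sample within total variation distance $\varepsilon$ in time polynomial in the input size and $\ln(1/\varepsilon)$.

We finish with the usual reduction from counting to sampling \cite{JVV}. Go through the edges in order. Estimate the marginal of the current edge from samples, fix it to the value that appears more likely, and continue in the resulting minor. With high probability each chosen value has conditional probability at least $1/3$. So polynomially many samples estimate all of these probabilities within relative error $O(\varepsilon/|E|)$. Their product is $\phi(A^*)/Z$, where $A^*$ is the final edge set, and $\phi(A^*)$ can be computed exactly.
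\end{proof}

\section{Spatial Mixing above the Critical Field}\label{sec:wsm}

We keep $\eta=\max_eh_c(q,v_e)$. Theorem \ref{thm:wsm} follows by comparing the influence inside a region with the influence on its boundary. The next lemma is also proved in Section \ref{sec:proof}.

\begin{lemma}\label{lem:boundary}
Consider a state with $h_x\geq\eta+\delta$ for all $x\notin W$. For every $\Lambda\subseteq V\setminus W$,
\[
\delta\sum_{x\in\Lambda}I(x)\ \leq\sum_{e=xx'\in F:\ x\in\Lambda,\ x'\notin\Lambda}J_e\,I(x').
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:wsm}]
Let $W=\{u\in U:\xi_u\neq1\}$, which we may assume is nonempty. A vertex of $U\setminus W$ has color $1$ in both measures. We delete it and, for each of its edges $e$, add $J_e$ to the field at the other endpoint. Let $f(A)=1$ if $A$ connects no two vertices of $W$ with different colors under $\xi$, and let $f(A)=0$ otherwise. This defines a state.

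Coloring the clusters as in Section \ref{sec:prelim} turns $\mu_+$ into the Gibbs measure with color $1$ on $U$. It turns $\mu_-$ into the Gibbs measure conditioned on $\xi$, provided the clusters meeting $W$ take their colors from $\xi$. Use the coupling of Lemma \ref{lem:main}(a), and give each cluster in $S_+$ the same color in both copies. The colorings then differ only on $S_-\setminus S_+$, so they differ at $o$ with probability at most $I(o)$.

Set $I=0$ on the deleted vertices, and let $a_r=\sum_{x\in\Lambda_r(o)}I(x)$. For $r<R$ the ball $\Lambda_r(o)$ avoids $U$, and Lemma \ref{lem:boundary} gives $\delta a_r\leq J_*(a_{r+1}-a_r)$. Therefore
\[
I(o)=a_0\leq(1+\delta/J_*)^{-R}\,a_R\leq(1+\delta/J_*)^{-R}\,|\Lambda_R(o)| .
\]

On $\Z^d$ take $\delta=h-h_c(q)$. We have $J_*\leq2dJ$, and balls grow polynomially. So the effect of the boundary coloring of a large box on any fixed finite set tends to zero, uniformly over boundary colorings. Hence any two Gibbs measures agree on every finite set.
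\end{proof}

\section{Proof of the Contraction Principle}\label{sec:proof}

\subsection{Splitting a State}

Fix a state and an edge $e=wu$ with $w\in W$ and $u\notin W$, and write $v=v_e$. For $A\subseteq F-e$, let $m(A)=1$ if $A$ connects $u$ to $W$, and let $m(A)=\bq$ otherwise. For $\frac1{1+v}\leq t\leq1$ we define two states on the graph $(V,F-e)$.
\begin{itemize}
\item The \emph{deleted} state keeps $W$ and $f$, and replaces $y_u$ by $ty_u$. Thus $h_u$ increases by $s=\ln(1/t)$.
\item The \emph{absorbed} state replaces $W$ by $W\cup\{u\}$, and replaces $f$ by
\[
f^\ab(A)=(1-t)\,m(A)f(A)+v\,f(A+e).
\]
\end{itemize}
Both satisfy Definition \ref{def:state}. Indeed, $m$ is nonincreasing because $\bq\geq1$. The value $f^\ab(A)$ is determined by the connections within $W\cup\{u\}$, and $f^\ab(\emptyset)\geq vf(\{e\})=vf(\emptyset)>0$. We mark the quantities of the two states by the superscripts $\dl$ and $\ab$, and we put $b=1+v-1/t$.

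\begin{lemma}\label{lem:split}
There are $t\in(\frac1{1+v},1]$ and $c\in(0,1)$ such that
\begin{equation}\label{eq:c}
c=\frac{Z_+^\dl}{tZ_+}=\frac{Z_-^\dl}{Z_-},\qquad 1-c=\frac{bZ_+^\ab}{Z_+}=\frac{y_uZ_-^\ab}{Z_-},
\end{equation}
and the following hold.
\begin{enumerate}
\item[(i)] Under $\mu_+$, the law of $(S,A\setminus\{e\})$ is $c\mu_+^\dl+(1-c)\mu_+^\ab$.
\item[(ii)] A sample from $\mu_-$ is obtained as follows. With probability $c$, sample from $\mu_-^\dl$. Otherwise, sample $(S,A)$ from $\mu_-^\ab$ and add $e$ to $A$ with probability $\theta(A)=vf(A+e)/f^\ab(A)$.
\end{enumerate}
In particular $I(x)=cI^\dl(x)+(1-c)I^\ab(x)$ for every vertex $x$.
\end{lemma}

\begin{proof}
Let $(S,A)$ be a pair in $(V,F-e)$, and let $\omega,\omega^\dl,\omega^\ab$ be its weights in the three states.

Suppose first that $S\cap W=\emptyset$. If $u\in S$, then $e$ cannot be added and $\omega=\omega^\dl/t$. If $u\notin S$, then $\omega=\omega^\dl=\omega^\ab$. In this case the pairs $(S,A)$ and $(S,A+e)$ have total weight $(1+v)\omega=\omega^\dl/t+b\,\omega^\ab$.

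Suppose next that $W\subseteq S$. If $u\notin S$, then $e$ cannot be added and $\omega=\omega^\dl$. If $u\in S$, then
\begin{equation}\label{eq:weights}
\omega^\dl=t\,m(A)\,y_u\,\omega^\ab,\qquad \omega=\omega^\dl+(1-t)\,m(A)\,y_u\,\omega^\ab,\qquad \omega(S,A+e)=v\,y_u\,\omega^\ab .
\end{equation}

Summing over pairs gives, for every $t$,
\[
Z_+=Z_+^\dl/t+bZ_+^\ab,\qquad Z_-=Z_-^\dl+y_uZ_-^\ab .
\]
The same identities prove (i) with $c_+(t)=Z_+^\dl/(tZ_+)$ in place of $c$, and (ii) with $c_-(t)=Z_-^\dl/Z_-\in(0,1)$ in place of $c$. It remains to find $t$ with $c_+(t)=c_-(t)$.

At $t=1/(1+v)$ we have $b=0$, so $c_+=1>c_-$. For $t=1$, let $\phi$ be the weight \eqref{eq:rc} with $y=0$ on $W$. Let $C_W(A)$ be the union of the clusters that meet $W$. Summing over $S$ gives
\begin{equation}\label{eq:Zpm}
Z_+=\sum_{A\subseteq F}\phi(A),\qquad Z_-=\sum_{A\subseteq F}\phi(A)\,f(A)\,y^{C_W(A)\setminus W}.
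\end{equation}
When $t=1$, the numbers $Z_\pm^\dl$ are these sums restricted to $e\notin A$. The functions $\mathbf 1[e\notin A]$ and $f(A)y^{C_W(A)\setminus W}$ are both nonincreasing, so Lemma \ref{lem:fkg} gives $c_-(1)\geq c_+(1)$. The required $t$ exists by continuity.
\end{proof}

\subsection{Proofs of Lemmas \ref{lem:main} and \ref{lem:boundary}}

\begin{proof}[Proof of Lemma \ref{lem:main}]
We use induction on $|F|$.

\medskip\noindent\emph{No edge leaves $W$.} In this case $f$ depends only on the edges inside $W$. Under both $\mu_+$ and $\mu_-$, the configuration outside $W$ is independent of these edges, and it has the same law. Taking it to be equal in the two copies proves (a), and shows that $\cI=T=0$.

Under $\mu_+$ the edges inside $W$ are present independently, with probabilities $p_e=v_e/(1+v_e)$. Their law under $\mu_-$ has density $f/\E_+f$ with respect to this product law, and $Z_-/Z_+=\E_+f$. So $\Phi$ is the relative entropy of these two laws. In particular $\Phi\geq0$, which is (b).

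For (c), reveal the edges inside $W$ one at a time. Let $\theta_e$ be the probability under $\mu_-$ that $e$ is present, given the earlier edges. Writing $\KL$ for the relative entropy of two Bernoulli laws, the chain rule gives
\[
\Phi=\sum_e\E_-\KL(\theta_e\|p_e),\qquad \Delta=\sum_e\E_-[p_e-\theta_e].
\]
If the earlier edges already connect the endpoints of $e$, then $f$ does not depend on $e$, and $\theta_e=p_e$. Otherwise we use $x\ln(x/x')\geq x-x'$ twice:
\[
\KL(\theta\|p)=\theta\ln\frac{\theta}{p/2}-\theta\ln2+(1-\theta)\ln\frac{1-\theta}{1-p}\ \geq\ \frac p2-\theta\ln2 .
\]
This gives $p_e-\theta_e\leq2\KL(\theta_e\|p_e)+\theta_e$. The expected sum of $\theta_e$ over edges of the second kind is the expected number of times two clusters merge, which is less than $|W|$. Hence $\Delta\leq2\Phi+|W|$, which is (c).

\medskip\noindent\emph{Some edge $e=wu$ leaves $W$.} Take $t$ and $c$ from Lemma \ref{lem:split}. By induction the lemma holds for the deleted and the absorbed state.

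For (a), use the coupling of the deleted state with probability $c$, and that of the absorbed state otherwise. Then restore $e$, using its conditional law in the $+$ copy and Lemma \ref{lem:split}(ii) in the $-$ copy. In the $+$ copy, $e$ can be added only if both its endpoints lie outside $S_+$. In the $-$ copy it can be added only in the absorbed case, and then both endpoints lie in $S_-\setminus S_+$. So no cluster inside $S_+$ is affected.

For (b) we compute the change in $\Phi-T$. The deleted state has the additional field $s$ at $u$, and $I^\ab(u)=1$. Therefore
\begin{equation}\label{eq:T}
T=c\bigl(T^\dl-sI^\dl(u)\bigr)+(1-c)\bigl(T^\ab+h_u-\eta\bigr).
\end{equation}
By \eqref{eq:c},
\[
\ln\frac{Z_+}{Z_-}=\ln\frac{Z_+^\dl}{Z_-^\dl}+s=\ln\frac{Z_+^\ab}{Z_-^\ab}+\ln b+h_u .
\]
By Lemma \ref{lem:split}(ii),
\[
\E_-[\ln f]=c\,\E_-^\dl[\ln f]+(1-c)\,\E_-^\ab\bigl[\theta\ln f(A+e)+(1-\theta)\ln f(A)\bigr],
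\]
where $\theta=\theta(A)$ and terms with coefficient zero are omitted. Let $a(A)=(1-t)m(A)+v$. Concavity of the logarithm gives
\[
\theta\ln\frac{f^\ab(A)}{f(A+e)}+(1-\theta)\ln\frac{f^\ab(A)}{f(A)}\ \leq\ \ln a(A).
\]
Combining the last three displays,
\begin{equation}\label{eq:Phi}
\Phi\ \geq\ c\,(\Phi^\dl+s)+(1-c)\Bigl(\Phi^\ab+h_u-\E_-^\ab\Bigl[\ln\frac{a(A)}b\Bigr]\Bigr).
\end{equation}

When we subtract \eqref{eq:T} from \eqref{eq:Phi}, the coefficient of $s$ is
\[
c\bigl(1+I^\dl(u)\bigr)=c\,\mu_+^\dl(u\notin S)+c\,\mu_-^\dl(u\in S).
\]
By \eqref{eq:c}, the first term equals $Z_+^\ab/(tZ_+)=(1-c)/(bt)$. For the second term we use that $f$ is nonincreasing, so that $f^\ab(A)\leq a(A)f(A)$. Together with \eqref{eq:weights} and \eqref{eq:c} this gives
\[
c\,\mu_-^\dl(u\in S)=\frac{y_u}{Z_-}\sum_{(S,A):\ W\cup\{u\}\subseteq S}t\,m(A)\,\omega^\ab(S,A)\,f(A)\ \geq\ (1-c)\,\E_-^\ab\Bigl[\frac{t\,m(A)}{a(A)}\Bigr].
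\]
Let $\Theta(A)$ be the quantity of Lemma \ref{lem:scalar} for $m=m(A)$. We have shown that
\begin{equation}\label{eq:slack}
\Phi-T\ \geq\ c\,(\Phi^\dl-T^\dl)+(1-c)(\Phi^\ab-T^\ab)+(1-c)\,\E_-^\ab[\Theta(A)].
\end{equation}
Since $\Theta(A)\geq0$, part (b) follows.

For (c), Lemma \ref{lem:split} gives
\[
\Delta=c\Delta^\dl+(1-c)\Delta^\ab+\mu_+(e\in A)-\mu_-(e\in A),\qquad \cI=c\,\cI^\dl+(1-c)(\cI^\ab+1).
\]
By \eqref{eq:c} and the second part of Lemma \ref{lem:scalar},
\[
\mu_+(e\in A)=\frac{vZ_+^\ab}{Z_+}=(1-c)\frac vb\ \leq\ (1-c)\bigl(2\,\E_-^\ab[\Theta(A)]+2+2\ln q\bigr).
\]
Now apply (c) to the deleted and the absorbed state, whose root sets have sizes $|W|$ and $|W|+1$. Using \eqref{eq:slack}, we get
\[
\Delta\leq2(\Phi-T)+|W|+(3+2\ln q)\bigl(c\,\cI^\dl+(1-c)\,\cI^\ab+(1-c)\bigr),
\]
which is (c).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:boundary}]
We again use induction on $|F|$. Suppose that an edge joins $W$ to a vertex outside $W\cup\Lambda$, and split the state along it. Both new states satisfy the hypothesis, and the edges leaving $\Lambda$ are unchanged. The claimed inequality is linear in $I$, so it follows from Lemma \ref{lem:split}.

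Suppose next that an edge $e$ has both endpoints in $W$. Delete it and replace $f(A)$ by $f(A)+v_ef(A+e)$. This gives a state with the same laws of $S$, and hence with the same influences, so induction applies.

In the remaining case, every edge in the set $F_W$ of edges meeting $W$ joins $W$ to $\Lambda$. Use the notation of \eqref{eq:Zpm}, and let $Z'$ be the sum of $\phi(A)$ over the sets $A$ disjoint from $F_W$. Lemma \ref{lem:fkg} gives $Z_+\leq Z'\prod_{e\in F_W}(1+v_e)$. We also have $Z_-\geq f(\emptyset)Z'$ and $f\leq f(\emptyset)$. Hence $\Phi\leq\sum_{e\in F_W}J_e$. By Lemma \ref{lem:main}(a,b),
\[
\delta\sum_{x\in\Lambda}I(x)\leq T\leq\Phi\leq\sum_{e\in F_W}J_e .
\]
This proves the claim, because $I=1$ on $W$ and $I\geq0$ everywhere.
\end{proof}

\section{Conclusions}

The critical field of the complete graph is the computational threshold for the ferromagnetic Potts model on general weighted graphs. It also bounds the region of non-uniqueness on $\Z^d$ in every dimension. Our hardness proof chooses the couplings as part of the input. For a single fixed edge weight $v$, we have an algorithm for $h>h_c(q,v)$, but we do not determine the exact threshold. It would also be interesting to find a zero-free region for $Z$ around the fields $h>h_c(q)$ that is uniform over all graphs. This would be an analogue of the Lee--Yang theorem for the Potts model.

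\end{document}
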